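\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathbb{X}}
\newcommand{\uH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Nin}{N_{\mathrm{in}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Nodal domains of Maass forms without $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ghosh, Reznikov and Sarnak showed, on the Lindel\"of hypothesis, that an even Hecke--Maass form of eigenvalue $\lambda$ on a congruence surface with a reflection has $\gg\lambda^{1/27-\eps}$ inert nodal domains. We give a short proof of the unconditional bound $\gg\lambda^{1/4}$, for compact and non-compact surfaces alike. The only arithmetic input is quantum unique ergodicity. Waldspurger's formula and subconvex sup-norm bounds are not needed: the analysis consists of a Rellich identity and one application of Cauchy--Schwarz to an automorphic kernel.
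\end{abstract}

\maketitle

\section{Introduction}

In the papers \cite{GRS1} and \cite{GRS2}, which we call I and II, Ghosh, Reznikov and Sarnak bound from below the number of nodal domains of Hecke--Maass forms on arithmetic surfaces having a reflection. The main result of II (Theorem 1.4 there) is the bound $\gg_\eps\lambda^{1/27-\eps}$, conditional on the Lindel\"of hypothesis for $\mathrm{GL}_2$ $L$-functions. The purpose of this note is to prove that theorem by a simpler argument, which also removes the hypothesis and raises the exponent to $\frac14$.

Let $\Gamma\subset\operatorname{PSL}_2(\R)$ be a lattice, possibly with elliptic and parabolic elements, and let $g$ be the genus of $\X=\Gamma\backslash\uH$. Suppose that $\X$ has an involution $\sigma$ induced by a reflection of $\uH$, with fixed set $\Sigma$. Throughout, $\phi$ is a real eigenfunction of the Laplacian with $\|\phi\|_2=1$ and $\phi\circ\sigma=\phi$. We write its eigenvalue as
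\[
\lambda=\tfrac14+t^2=h^{-2},\qquad t\geq1 .
\]
A nodal domain $\Omega$ of $\phi$ is \emph{inert} if $\sigma\Omega=\Omega$, and $\Nin(\phi)$ is the number of these. Fix a geodesic segment $\beta\subset\Sigma$. As we want lower bounds we are free to shrink it. So we assume that $\beta$ has length at most $1$ and lies in an embedded open disc, centred on $\beta$ and free of elliptic points. We parametrize $\beta$ by arclength $s$, write $\phi(s)$ for the restriction, and let $n_\phi$ be its number of sign changes.

A sequence of eigenfunctions with $\lambda\to\infty$ \emph{satisfies QUE} if
\begin{equation}\label{QUE}
\langle\Op_h(a)\phi,\phi\rangle\longrightarrow\int_{S^*\X}a\dd\mu_L
\end{equation}
for all $a\in C_c^\infty(T^*\X)$ supported away from the elliptic points. Here $\mu_L$ is the Liouville probability measure. This is the semiclassical form of the condition on operators of order zero used in II; see \cite{JJ} and \cite[Ch.~5]{Zw}. The arithmetic QUE theorem states that \emph{if $\Gamma$ is a congruence lattice, then every sequence of Hecke--Maass forms with $\lambda\to\infty$ satisfies \eqref{QUE}}. It is due to Lindenstrauss \cite{Li}, with Soundararajan \cite{So} excluding escape of mass. For quaternion algebras over general number fields see \cite{SS}, where the microlocal lifts are shown to converge to Haar measure. This theorem, which II also uses, is the only deep result that we quote.

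The proof in II compares integrals of $\phi$ and of $|\phi|$ along $\Sigma$. It needs an $L^2$ restriction bound derived from QUE, a subconvex $L^\infty$ bound proved by amplification, and Waldspurger's formula combined with the Lindel\"of hypothesis. We keep only its first, topological, step. Section 2 gives a direct proof of the following slightly weaker form of it.

\begin{theorem}\label{thm-top}
We have $\Nin(\phi)\geq\frac12n_\phi-2g$.
\end{theorem}

To find sign changes we work with the sum of two values half a wavelength apart,
\[
u(s)=\phi(s)+\phi(s+\pi h).
\]
The coefficients are positive, so a sign change of $u$ forces one of $\phi$ nearby. At the same time the sum cancels the waves $e^{\pm is/h}$ that run along $\beta$, over which we have no control. In Section 3 we show that $u$ is negatively correlated with its shift by one wavelength. Put
\[
c_0=-J_0(\pi)-2J_0(2\pi)-J_0(3\pi).
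\]
Since $J_0(\pi)=-0.3042\ldots$, $J_0(2\pi)=0.2202\ldots$ and $J_0(3\pi)=-0.1812\ldots$, we have $c_0>0.04$.

\begin{theorem}\label{thm-corr}
Let $w$ be smooth and supported in the interior of $\beta$. Along any sequence of even eigenfunctions satisfying QUE,
\[
\int w(s)\,u(s)\,u(s+2\pi h)\dd s\longrightarrow-\frac{2c_0}{\Area(\X)}\int w(s)\dd s .
\]
\end{theorem}

The integrand, for $w\ge0$, can be negative only near a sign change. So if there were few sign changes, $u$ would have a fixed amount of $L^2$ mass on a small set. Section 4 shows that this does not happen. Neither arithmetic nor QUE is involved.

\begin{theorem}\label{thm-small}
There is an absolute constant $C$, and for each $T\geq1$ a constant $C_T$ depending only on $T$, $\X$ and $\beta$, such that
\[
\int_Au(s)^2\dd s\leq\frac CT+C_T\,\lambda^{1/4}\,|A|
\]
for every $\phi$ and every measurable set $A$ with $A\cup(A+\pi h)\subset\beta$.
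\end{theorem}

In Section 5 these combine in a few lines to give the main result.

\begin{theorem}\label{thm-main}
Let $\X$ be a congruence surface, compact or not, and let $\phi$ be a $\sigma$-even Hecke--Maass form on $\X$. Then, as $\lambda\to\infty$,
\[
\Nin(\phi)\gg\lambda^{1/4},
\]
with an implied constant depending only on $\X$ and $\sigma$. The same holds on any $\X$ along any sequence of even eigenfunctions satisfying QUE.
\end{theorem}

\begin{remark}\

\noindent(a) The domains that we count all meet $\beta$. The result therefore holds for the domains meeting any prescribed segment of $\Sigma$, whether $\Sigma$ is compact or runs into cusps. The expected order is $\lambda^{1/2}$. Since \eqref{QUE} comes with no rate, we do not know how large $\lambda$ must be.

\noindent(b) On any closed hyperbolic surface with a reflection, quantum ergodicity \cite{Z1} shows that the bound holds for a density one subsequence of any orthonormal basis of even eigenfunctions. In constant curvature this improves the logarithmic bound of \cite{Z2}.
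\end{remark}

We close with the sources of the argument. Jang and Jung \cite{JJ} proved that $\Nin(\phi)\to\infty$ under QUE. They used a Rellich identity, following \cite{CTZ}, and the fact that $J_0$ takes negative values. Theorem \ref{thm-corr} is a variant of their computation. Correlations at the scale of a wavelength were used for Eisenstein series by Jung and Young \cite{JY}.

The closest work is the recent preprint of Zenz \cite{Ze}, who proves $\Nin(\phi)\gg\lambda^{1/12-\eps}$ unconditionally on the modular surface. He obtains a correlation formula of the type of Theorem \ref{thm-corr} from the Fourier expansion and Dirichlet polynomial estimates. He then observes that the negative part of the integrand lives on a set of measure $O(hn_\phi)$, and finishes with the sup-norm bound of Iwaniec and Sarnak \cite{IS}. We take the covering observation from him.

What is new here is Theorem \ref{thm-small}, and its use in place of a sup-norm bound. Its proof borrows the narrow spectral window of B\'erard \cite{Be}, and the device of testing an eigenfunction against a function carried by a small set, as in \cite{Bo,Sog,XZ}. Passing from $\phi$ to $u$ makes the main term in that argument $O(1/T)$ for every set $A$. A fixed large $T$ is then enough, and no amplifier is required.

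\section{Geometric preliminaries}

\subsection{Coordinates near the fixed set}\label{coord}
After conjugating $\Gamma$ we may assume that $\sigma(z)=-\bar z$, that the disc about $\beta$ lifts to a disc $\mathcal D\subset\uH$ centred at $i$, and that $\beta$ lifts to a segment of the imaginary axis. The translates $\gamma\mathcal D$ with $\gamma\neq1$ miss $\mathcal D$. Hence for some $r_0>0$,
\begin{equation}\label{sep}
d(\beta,\gamma\beta)\geq r_0\qquad(\gamma\in\Gamma,\ \gamma\neq1).
\end{equation}
Write $z=e^s(\sin\theta+i\cos\theta)$ with $|\theta|<\pi/2$, and put $q(\theta)=\cos^{-2}\theta$. The metric is $q\,(\mathrm ds^2+\mathrm d\theta^2)$ and the area element is $\mathrm d\mu=q\dd s\dd\theta$. The reflection is $\theta\mapsto-\theta$, and $\beta$ lies on $\theta=0$. The eigenvalue equation becomes
\begin{equation}\label{pde}
h^2(\phi_{ss}+\phi_{\theta\theta})+q(\theta)\,\phi=0 .
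\end{equation}

\subsection{The nodal count}
We prove Theorem \ref{thm-top}. Let $m=\lfloor n_\phi/2\rfloor$; we may assume $n_\phi\geq1$. Replacing $\phi$ by $-\phi$ if necessary, choose points $x_0<x_1<\dots<x_{2m}$ on $\beta$ with $(-1)^j\phi(x_j)>0$. Suppose they lie in $N^+$ positive and $N^-$ negative nodal domains. Each of these domains contains a fixed point of $\sigma$, and so is inert.

We use chains with coefficients in $\F_2$. For $1\leq j\leq m$ put $I_j=[x_{2j-2},x_{2j}]$ and $y_j=x_{2j-1}$. Let $\mathcal A\subset\F_2^m$ be the space of vectors $a$ for which every nodal domain contains an even number of the points of $\partial\sum a_jI_j$. Let $\mathcal B\subset\F_2^m$ be the space of vectors $b$ for which every nodal domain contains an even number of the points of $\sum b_jy_j$. The $N^+$ linear conditions defining $\mathcal A$ add up to zero, so
\[
\dim\mathcal A\geq m-N^++1,\qquad\dim\mathcal B\geq m-N^- .
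\]
The dot product is non-degenerate on $\F_2^m$. Its restriction to $\mathcal A\times\mathcal B$ therefore has rank at least
\begin{equation}\label{rank}
\dim\mathcal A+\dim\mathcal B-m\geq m+1-N^+-N^- .
\end{equation}

For $a\in\mathcal A$, join the points of $\partial\sum a_jI_j$ in pairs by paths in $\{\phi>0\}$. Together with $\sum a_jI_j$ these paths form a cycle $Y_a$. For $b\in\mathcal B$, join the points of $\sum b_jy_j$ in pairs by smooth paths in $\{\phi<0\}$ which are transverse to $\beta$ and perpendicular to it at their ends. Together with their mirror images these form a cycle $Z_b$ in $\{\phi<0\}$.

The cycles $Y_a$ and $Z_b$ can meet only inside the $I_j$. Now $Z_b$ crosses $\beta$ once at each $y_j$ with $b_j=1$. Its other crossings come in pairs, since a path and its mirror image cross at the same point. So the intersection number of $Y_a$ and $Z_b$ modulo $2$ is $a\cdot b$.

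This number depends only on the classes of the cycles in $H_1(\overline\X;\F_2)\cong\F_2^{2g}$, where $\overline\X$ is the closed surface obtained by filling in the cusps. Letting $a$ and $b$ run over bases, we see that the rank in \eqref{rank} is at most $2g$. Thus
\[
\Nin(\phi)\geq N^++N^-\geq m+1-2g\geq\tfrac12n_\phi-2g. \qed
\]

\section{A negative correlation on the geodesic}

\subsection{QUE in coordinates}
Let $(\xi,\eta)$ be dual to $(s,\theta)$. The unit covectors at $(s,\theta)$ form the circle $\xi^2+\eta^2=q(\theta)$, and we write $\langle m\rangle_\theta$ for the mean of a function $m(\xi,\eta)$ over this circle. We consider operators
\begin{equation}\label{L}
L\phi=(h\partial_s)^j(h\partial_\theta)^l\int\phi(s+hy,\theta)\dd\rho(y),
\end{equation}
where $\rho$ is a fixed finite real measure of compact support on $\R$. Such an operator is the Fourier multiplier $m(hD)$ with symbol $m=(i\xi)^j(i\eta)^l\int e^{iy\xi}\dd\rho(y)$.

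\begin{lemma}\label{lem-weak}
Let $L_1,L_2$ be of the form \eqref{L}, with symbols $m_1,m_2$, and let $\psi\in C_c^\infty(\mathcal D)$. Along a sequence satisfying QUE,
\[
\iint\psi\,(L_1\phi)(L_2\phi)\dd s\dd\theta\longrightarrow\frac1{\Area(\X)}\iint\psi\,\langle m_1\overline{m_2}\rangle_\theta\dd s\dd\theta .
\]
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\mathcal D)$ equal to $1$ near $\supp\psi$. For small $h$ we have $L_i\phi=m_i(hD)(\chi\phi)$ on $\supp\psi$. Interior elliptic estimates for \eqref{pde} give $\|(h\partial)^\alpha(\chi\phi)\|_2\ll_\alpha1$ for every multi-index $\alpha$. So if we replace $m_i$ by a smooth truncation $\tilde m_i$ which agrees with it for $\xi^2+\eta^2\leq R^2$, the integral changes by $O(1/R)$. After truncation it equals $\langle\Op_h(a)\phi,\phi\rangle+O_R(h)$, with $a=q^{-1}\psi\,\tilde m_1\overline{\tilde m_2}$ compactly supported. Apply \eqref{QUE} and let $R\to\infty$.
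\end{proof}

\subsection{Proof of Theorem \ref{thm-corr}}
Put
\[
U(s,\theta)=\phi(s+2\pi h,\theta)+\phi(s+3\pi h,\theta),\qquad
V(s,\theta)=\int_0^\pi\phi(s+hy,\theta)\sin y\dd y .
\]
Both are even in $\theta$. Both solve \eqref{pde}, whose coefficients do not depend on $s$. Two integrations by parts give
\begin{equation}\label{V}
V+h^2V_{ss}=\phi(s,\theta)+\phi(s+\pi h,\theta).
\end{equation}
On $\theta=0$ we therefore have $U_\theta=0$, and $-h^2V_{\theta\theta}=u(s)$ by \eqref{pde}. Hence, if
\[
Q=h^2(U_\theta V_\theta-UV_{\theta\theta}),\qquad E(\theta)=\int w(s)\,Q(s,\theta)\dd s,
\]
then $E(0)$ is the integral in the theorem. We show that $E(0)$ is close to an average of $E$, which QUE evaluates.

Using \eqref{pde} for $U$, and its $\theta$-derivative for $V$, we get the Rellich identity
\[
Q_\theta=h^2(U_{\theta\theta}V_\theta-UV_{\theta\theta\theta})=q'UV+h^2\,\partial_s(UV_{s\theta}-U_sV_\theta).
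\]
It follows that
\[
E'(\theta)=\int\Big(wq'\,UV-w'\,U\cdot h^2V_{s\theta}+w'\,hU_s\cdot hV_\theta\Big)\dd s .
\]
Each of the six functions built from $U$ and $V$ here has the form $L\phi$. By Lemma \ref{lem-weak}, the integral of its square over $\supp w\times[-\delta,\delta]$ has upper limit $O(\delta)$, for small fixed $\delta>0$. By Cauchy--Schwarz,
\[
\limsup_{h\to0}\int_{-\delta}^{\delta}|E'(\theta)|\dd\theta\ll\delta .
\]
If $\psi_\delta\geq0$ is smooth, supported in $(-\delta,\delta)$ and of integral $1$, we conclude that
\begin{equation}\label{avg}
\limsup_{h\to0}\Big|E(0)-\int E(\theta)\psi_\delta(\theta)\dd\theta\Big|\ll\delta .
\end{equation}

Let $m_U$ and $m_V$ be the symbols of $\phi\mapsto U$ and $\phi\mapsto V$. Each of the two terms of $Q$ contributes $\eta^2m_U\overline{m_V}$ in Lemma \ref{lem-weak}, so
\[
\int E\,\psi_\delta\dd\theta\longrightarrow\frac2{\Area(\X)}\int w\dd s\int\langle\eta^2m_U\overline{m_V}\rangle_\theta\,\psi_\delta(\theta)\dd\theta .
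\]
The mean on the right is continuous in $\theta$. By \eqref{avg} with $\delta\to0$, it remains to check that its value at $\theta=0$ is $-c_0$. We have $m_U=e^{2\pi i\xi}(1+e^{i\pi\xi})$, and $(1-\xi^2)m_V=1+e^{i\pi\xi}$ by \eqref{V}. On the circle $\xi^2+\eta^2=1$ this gives
\[
\eta^2m_U\overline{m_V}=e^{i\pi\xi}+2e^{2\pi i\xi}+e^{3\pi i\xi}.
\]
Since $\langle e^{ix\xi}\rangle_0=J_0(x)$, the mean is $-c_0$. \qed

\section{An upper bound for the mass on small sets}

\subsection{The spherical function}
Let $\omega_\tau(r)=P_{-1/2+i\tau}(\cosh r)$. We need the following crude form of its classical approximation by a Bessel function.

\begin{lemma}\label{lem-sph}
For $0\leq r\leq R$ and all real $\tau$,
\[
\omega_\tau(r)=J_0(r/h)+O_R\big(h^{1/2}(1+|\tau-t|)\big).
\]
\end{lemma}

\begin{proof}
We may assume $r>0$. Mehler's integral \cite[\S7.4]{Le}, with $v=r\cos\alpha$, gives
\[
\omega_\tau(r)=\frac1\pi\int_{-r}^r\frac{e^{i\tau v}\dd v}{\sqrt{2\cosh r-2\cosh v}}
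=\frac1\pi\int_0^\pi e^{i\tau r\cos\alpha}\sqrt{S(r\cos^2\tfrac\alpha2)\,S(r\sin^2\tfrac\alpha2)}\dd\alpha,
\]
where $S(x)=x/\sinh x$. Thus
\[
\omega_\tau(r)-J_0(r/h)=\frac1\pi\int_0^\pi e^{i(r/h)\cos\alpha}p(\alpha)\dd\alpha,
\]
with
\[
p(\alpha)=e^{i(\tau-1/h)r\cos\alpha}\sqrt{S(r\cos^2\tfrac\alpha2)\,S(r\sin^2\tfrac\alpha2)}-1 .
\]
As $S$ is smooth and positive, $S(0)=1$ and $|1/h-t|\leq1$, we have $|p|+|p'|\ll_Rr(1+|\tau-t|)$. By van der Corput's lemma,
\begin{equation}\label{vdc}
\int_0^{\alpha_0}e^{ix\cos\alpha}\dd\alpha\ll x^{-1/2}\qquad(x>0,\ 0\leq\alpha_0\leq\pi).
\end{equation}
One integration by parts now bounds the difference by $O_R\big((h/r)^{1/2}\,r\,(1+|\tau-t|)\big)$.
\end{proof}

\subsection{The automorphic kernel}
Fix an even function $f\geq0$ on $\R$, with $f(0)=1$, whose Fourier transform is smooth and supported in $[-1,1]$. For $T\geq1$ put
\[
H(\tau)=f(T(\tau-t))+f(T(\tau+t)),
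\]
so that $H(t)\geq1$. We recall the properties of the Selberg transform \cite[\S1.8]{Iw}. There is a real point-pair invariant $k_0$, supported in distances at most $T$, which acts on eigenfunctions of eigenvalue $\frac14+\tau^2$ as multiplication by $H(\tau)$. Its convolution square $k=k_0*k_0$ is supported in distances $r\leq2T$, and
\[
k(r)=\frac1{2\pi}\int_0^\infty H(\tau)^2\,\omega_\tau(r)\,\tau\tanh(\pi\tau)\dd\tau .
\]
For $\tau\geq0$ we have $H(\tau)^2\ll(1+T|\tau-t|)^{-4}$. This gives
\begin{equation}\label{k0}
0\leq k(0)\ll\frac1{hT}
\end{equation}
with an absolute constant, and also $\int_0^\infty H(\tau)^2(1+|\tau-t|)\,\tau\dd\tau\ll1/h$. So Lemma \ref{lem-sph} yields
\[
k(r)=k(0)J_0(r/h)+O_T(h^{-1/2})\qquad(0\leq r\leq2T).
\]
By \eqref{vdc}, $J_0(x)\ll x^{-1/2}$, and hence $k(r)\ll_Th^{-1/2}$ for $r\geq r_0$.

Now let $K(z,z')=\sum_{\gamma\in\Gamma}k(d(z,\gamma z'))$. For $z,z'\in\beta$ only $O_T(1)$ terms are non-zero. By \eqref{sep}, those with $\gamma\neq1$ are $O_T(h^{-1/2})$. We conclude that
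\begin{equation}\label{K}
K(s,s')=k(0)\,J_0\Big(\frac{s-s'}h\Big)+O_T(h^{-1/2})\qquad(s,s'\in\beta).
\end{equation}

\subsection{Proof of Theorem \ref{thm-small}}
Put $F=u\mathbf 1_A$ and $M=\int_Au^2\dd s=\|F\|_2^2$. Let $\nu$ be the real measure on $\beta$ with density $F(s)+F(s-\pi h)$. Then
\begin{equation}\label{nu}
\int\phi\dd\nu=\int Fu\dd s=M,\qquad\|\nu\|\leq2\|F\|_1\leq2(|A|M)^{1/2},
\end{equation}
where $\|\nu\|$ is the total variation. The function $\Psi(z)=\sum_\gamma\int k_0(d(\gamma z,s))\dd\nu(s)$ has compact support on $\X$. Unfolding gives
\[
\int_\X\Psi\phi\dd\mu=H(t)M,\qquad\int_\X\Psi^2\dd\mu=\iint K(s,s')\dd\nu(s)\dd\nu(s').
\]
By Cauchy--Schwarz, \eqref{K} and \eqref{nu},
\begin{equation}\label{CS}
M^2\leq k(0)\iint J_0\Big(\frac{s-s'}h\Big)\dd\nu(s)\dd\nu(s')+O_T\big(h^{-1/2}|A|M\big).
\end{equation}

Write $\widehat F(x)=\int F(s)e^{-isx}\dd s$, so that $\widehat\nu(\xi/h)=(1+e^{-i\pi\xi})\widehat F(\xi/h)$. Since $J_0(x)=\frac1\pi\int_{-1}^1e^{ix\xi}(1-\xi^2)^{-1/2}\dd\xi$, the double integral in \eqref{CS} equals
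\[
\frac1\pi\int_{-1}^1\frac{4\cos^2(\pi\xi/2)}{\sqrt{1-\xi^2}}\,\big|\widehat F(\xi/h)\big|^2\dd\xi .
\]
The cosine vanishes at $\xi=\pm1$, so the weight is bounded. (This is where we need $u$ rather than $\phi$.) By Plancherel's theorem the integral is $O(hM)$, with an absolute constant. With \eqref{k0}, the inequality \eqref{CS} becomes
\[
M^2\leq\frac CT\,M+C_T\,h^{-1/2}|A|\,M .
\]
Since $h^{-1/2}=\lambda^{1/4}$, this proves the theorem. \qed

\section{Sign changes and nodal domains}

We prove Theorem \ref{thm-main}, beginning with a sequence of even eigenfunctions that satisfies QUE. Fix a non-zero smooth function $w$ with $0\leq w\leq1$, supported in the interior of $\beta$, and put $c=c_0\int w\dd s/\Area(\X)>0$. For large $\lambda$ we have $\supp w+[0,3\pi h]\subset\beta$, and by Theorem \ref{thm-corr}
\begin{equation}\label{neg}
\int w(s)\,u(s)\,u(s+2\pi h)\dd s\leq-c .
\end{equation}
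In particular the analytic function $\phi(s)$ is not identically zero, so it has finitely many zeros on $\beta$. Let
\[
A=\{s\in\supp w:\ u(s)\,u(s+2\pi h)<0\}.
\]
If $s\in A$, then $\phi$ takes both signs among the points $s$, $s+\pi h$, $s+2\pi h$ and $s+3\pi h$. It therefore changes sign in $(s,s+3\pi h)$, and so $|A|\leq3\pi h\,n_\phi$. From \eqref{neg} and Theorem \ref{thm-small}, applied to $A$ and to $A+2\pi h$, we obtain
\[
c\leq\int_A|u(s)\,u(s+2\pi h)|\dd s\leq\frac12\int_Au^2\dd s+\frac12\int_{A+2\pi h}u^2\dd s
\leq\frac CT+3\pi C_T\,\lambda^{-1/4}\,n_\phi .
\]
Taking $T=\max(1,2C/c)$ gives
\[
n_\phi\geq\frac c{6\pi C_T}\,\lambda^{1/4}.
\]
Theorem \ref{thm-top} now shows that $\Nin(\phi)\gg\lambda^{1/4}$ for large $\lambda$.

The constant depends only on $\X$ and $\beta$, and not on the sequence. On a congruence surface every sequence of Hecke--Maass forms with $\lambda\to\infty$ satisfies QUE. The bound therefore holds for all even Hecke--Maass forms of sufficiently large eigenvalue. \qed

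\end{document}
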